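\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\QNM}{\mathrm{QNM}}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Weyl law for all QNM]{A Weyl law for all QNM of Schwarzschild and Schwarzschild--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Schwarzschild or Schwarzschild--de Sitter black hole has $cR^3+\OO(R^{2-\delta})$ quasinormal modes (QNM) in the disc of radius $R$, and we compute $c$. For these black holes this is the Weyl law conjectured by Jaramillo et al. Earlier asymptotics, due to Hitrik--Zworski and Stucker, hold in a thin sector below the real axis. The law follows from Bohr--Sommerfeld rules which locate every mode of angular momentum $\ell\gg1$ and modulus at most $\varepsilon\ell^4$. When the cosmological constant is positive, a family of purely imaginary modes contributes to the leading term.
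\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Consider the wave equation on a Schwarzschild ($\Lambda=0$) or Schwarzschild--de Sitter ($0<\Lambda<1/9m^2$) black hole of mass $m$. Let $\QNM_\ell$ be the set of its quasinormal modes of angular momentum $\ell$ (see \S\ref{s:out}). It lies in $\mathbb C$ when $\Lambda>0$, and in the plane cut along $-i[0,\infty)$ when $\Lambda=0$. Counting with multiplicities, we put
\begin{align*}
N(R)&:=\sum_{\ell\ge0}(2\ell+1)\,|\{\lambda\in\QNM_\ell: 1\le|\lambda|\le R\}|,\\
N_t(R)&:=\sum_{\ell\ge0}(2\ell+1)\,|\{\lambda\in\QNM_\ell: 1\le|\lambda|\le R,\ -t<\arg\lambda\le0\}|.
\end{align*}
The condition $|\lambda|\ge1$ omits finitely many modes; for $\Lambda=0$ see \cite{St1}.

J\'ez\'equel \cite{Je} proved that $N(R)=\OO(R^3)$ when $\Lambda>0$. Hitrik and Zworski \cite{HZ}, extending the description in strips by S\'a Barreto--Zworski \cite{SZ}, showed that $N_t(R)=c_tR^3+o(R^3)$ for $\Lambda>0$ and {\em sufficiently small} $t$, and obtained the corresponding lower bound for $\Lambda=0$. Stucker \cite{St2} recently proved the asymptotics for $\Lambda=0$, again for small $t$. On numerical evidence, Jaramillo et al.\ \cite{JM} conjectured a cubic law for $N(R)$ itself; see also \cite{BJ}. We prove it here, and we remove the restriction on $t$.

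The answer is given in terms of
\[
F(z):={}_2F_1(\tfrac16,\tfrac56;1;z),\qquad \omega_0:=\frac{(1-9\Lambda m^2)^{1/2}}{3\sqrt3\,m},\qquad \sigma_0:=(\Lambda/3)^{1/2},
\]
and of two actions, holomorphic in the right half-plane:
\begin{equation}\label{eq:SB}
S(\omega):=\omega\int_{\omega_0}^{\omega}F\big(27m^2(\omega_0^2-s^2)\big)\frac{ds}{s^2},\qquad
B(\sigma):=\sigma\int_{\sigma_0}^{\sigma}F\big(27m^2(\sigma_0^2-s^2)\big)\frac{ds}{s^2}.
\end{equation}
The second is used only when $\Lambda>0$. We show in \S\ref{s:act} that for $y\ge0$ the equations
\[
S(G(y))=-iy,\quad \Re G(y)>0,\qquad\qquad B(H(y))=y,\quad H(y)\ge\sigma_0,
\]
have unique solutions, and that $\arg G$ decreases strictly from $0$ to $-\pi/2$.

\begin{theo}\label{t:1}
Let $0\le\Lambda<1/9m^2$. There exists $\delta>0$ such that, as $R\to\infty$,
\begin{equation}\label{eq:weyl}
N(R)=c(m,\Lambda)R^3+\OO(R^{2-\delta}),
\end{equation}
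\begin{equation}\label{eq:const}
c(m,\Lambda)=\frac43\int_0^\infty\frac{dy}{|G(y)|^3}+\int_{\sigma_0}^\infty F\big(27m^2(\sigma_0^2-s^2)\big)\frac{ds}{s^4},
\end{equation}
where the last integral is omitted if $\Lambda=0$. For every $0<t<\pi/2$,
\begin{equation}\label{eq:sector}
N_t(R)=\frac23R^3\int_0^{y_t}\frac{dy}{|G(y)|^3}+\OO(R^2),\qquad \arg G(y_t)=-t .
\end{equation}
If for $\Lambda>0$ only the poles of the cut-off resolvent are counted, then \eqref{eq:sector} is unchanged and \eqref{eq:weyl} holds with the remainder $\OO(R^{3-\delta})$.
\end{theo}

The last sentence is needed because two definitions are in use for $\Lambda>0$. We count modes which are smooth across the horizons, as in \cite{Va}, while \cite{SZ,Je} count poles of the resolvent cut off to the exterior. The two can differ only at a discrete set of points of the imaginary axis. The second integral in \eqref{eq:const} comes from modes on that axis, which no sector in \eqref{eq:sector} detects.

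Theorem \ref{t:1} is deduced from a description of the individual modes. Throughout, $\mathbb N=\{0,1,\dots\}$ and
\[
L:=\ell+\tfrac12,\qquad \nu:=n+\tfrac12 .
\]

\begin{theo}\label{t:2}
Let $0\le\Lambda<1/9m^2$. There exist $\varepsilon,\ell_0,n_0>0$ such that for $\ell\ge\ell_0$, with multiplicities,
\[
\QNM_\ell\cap\{|\lambda|\le\varepsilon L^4\}=\{\lambda_{\ell,n},\,-\bar\lambda_{\ell,n},\,\mu_{\ell,n}:n\in\mathbb N\}\cap\{|\lambda|\le\varepsilon L^4\},
\]
where the $\mu_{\ell,n}$ are present only if $\Lambda>0$, and, uniformly in $\ell$ and $n$,
\begin{align}
\lambda_{\ell,n}&=L\,G(\nu/L)+\OO\big(L^{-4/3}(L+\nu)^{1/3}\big),\label{eq:lam}\\
\mu_{\ell,n}&=-iL\,H(\nu/L)+\OO\big(L^{-4/3}(L+\nu)^{1/3}+\nu^{-1}\big).\label{eq:mu}
\end{align}
The $\lambda_{\ell,n}$ are simple. For $n\ge n_0$ the $\mu_{\ell,n}$ are simple and purely imaginary.
\end{theo}

\noindent{\bf Remarks.} 1. Near $0$, $G(y)$ is the function $G_0(2\pi y)$ of \cite{HZ}. The differential equation \eqref{eq:ode} below gives, for $\Lambda=0$,
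\[
G(y)=\omega_0\big(1-iy-\tfrac5{36}y^2-\tfrac{235}{3888}iy^3+\cdots\big),
\]
which matches the coefficients computed there. For small $n/\ell$ the expansion in \cite{HZ} is exponentially accurate, and so much finer than \eqref{eq:lam}. What is new in Theorem \ref{t:2} is its range and the completeness of the list. The constant in \eqref{eq:sector} is $\frac23\omega_0^{-3}t+\OO(t^3)$, in agreement to that order with \cite{HZ} and consistent with \cite{St2}.

\noindent 2. For $\Lambda=0$, hypergeometric formulas for the action and a formal Bohr--Sommerfeld rule appear in Hatsuda--Kimura \cite{HK}. Purely imaginary modes for $\Lambda>0$ were found numerically by Jansen \cite{Ja}, and the de Sitter limit of the spectrum was studied by Hintz--Xie \cite{HX2}.

\noindent 3. The proofs apply without change to the electromagnetic and axial gravitational Regge--Wheeler potentials ($s=1,2$, $\ell\ge s$). For these, $U$ in \eqref{eq:pU} is replaced by $-\frac14+2(1-s^2)mu$. We do not locate the modes with $|\lambda|>\varepsilon L^4$, which are too few to affect \eqref{eq:weyl}, and we make no claim that $\delta$ is optimal.

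\medskip
\noindent{\bf Outline of the proof.} Let $W(\lambda)$ be the Wronskian of the two outgoing solutions. Since $W(-\lambda)\ne0$ for $\Im\lambda<0$, the QNM are the zeros of $W(\lambda)W(-\lambda)$ in the lower half-plane. In \S\ref{s:rw} we express this product through monodromy along paths that pass between the event horizon and the singularity $r=0$. The idea comes from physics: see Motl--Neitzke \cite{MN} for such paths, \cite{CL,CN} for scattering coefficients in terms of monodromy, and \cite{JR} for a recent WKB study of monodromy traces in the anti-de Sitter case.

The difficulty is to find, for {\em every} value of $\lambda/L$, paths on which the WKB approximation is valid. In the variable $u=1/r$ the leading part of the potential is a cubic polynomial, which is real on the real axis and on a hyperbola. In \S\ref{s:wkb} we build the paths from these curves and one further trajectory. They stay away from the turning points even at the top of the barrier, so no connection formulas are needed. Near the imaginary axis, for $\Lambda>0$, we replace a closed loop by three open paths and use the identity $M+M^{-1}=(\tr M)I$. The outcome is a single uniform formula, Proposition \ref{p:main}, whose phases are studied in \S\ref{s:act}. Its zeros are found in \S\ref{s:zeros} and counted in \S\ref{s:count}, with the help of a lattice point estimate proved in the appendix.

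Positive constants $c,C$ depend only on $m$ and $\Lambda$, and $\br{z}:=(1+|z|^2)^{1/2}$.

\section{The Regge--Wheeler equation and its monodromy}\label{s:rw}

\subsection{Outgoing solutions}\label{s:out}
Let $f=1-2m/r-\Lambda r^2/3$ and $dx=dr/f$. The Regge--Wheeler equation is
\begin{equation}\label{eq:RW}
\partial_x^2\psi=(V_\ell-\lambda^2)\psi,\qquad V_\ell=f\big(\ell(\ell+1)r^{-2}+r^{-1}f'(r)\big).
\end{equation}
In the variable $u=1/r$ we have $dx=-du/p$ and $V_\ell=p(L^2+U)$, where
\begin{equation}\label{eq:pU}
P:=u^2-2mu^3,\qquad p:=P-\sigma_0^2,\qquad U:=-\tfrac14+2mu-2\sigma_0^2u^{-2}.
\end{equation}
The critical points of $p$ are $0$ and $u_c=1/3m$, and $p(u_c)=\omega_0^2$. If $\Lambda>0$, the roots of $p$ are $u_0<0<u_+<u_-$, with $u_+<u_c<u_-$. Here $u_-$ is the event horizon and $u_+$ the cosmological horizon. Put $\kappa_\bullet=|p'(u_\bullet)|/2$. The residues of $du/p$ sum to zero, so
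\begin{equation}\label{eq:kappa}
\kappa_+^{-1}-\kappa_-^{-1}=\kappa_0^{-1}.
\end{equation}
If $\Lambda=0$, then $u_0=u_+=0$, $u_-=1/2m$ and $\kappa_-=1/4m$.

For $\Lambda>0$ the singularity of \eqref{eq:RW} at $u=0$ has trivial monodromy. Indeed, $v=u\psi$ solves
\[
pv''+(p'-2p/u)v'=(\ell(\ell+1)-\lambda^2/p)v,
\]
with exponents $0$ and $3$. Since $p=p(0)+\OO(u^2)$, a function $1+au^2$ solves this modulo $\OO(u^2)$, and hence no logarithm occurs.

We use the standard solutions at singular points \cite[Chapters 5 and 7]{Ol}. At a horizon $u_\pm\neq0$, $\phi_\pm(\lambda)$ is the solution for which $e^{\mp i\lambda x}\phi_\pm$ is holomorphic at $u_\pm$ and equal to $1$ there. The quotient $\phi_\pm(\lambda)/\Gamma(1-i\lambda/\kappa_\pm)$ is entire in $\lambda$. If $\Lambda=0$, $\phi_+(\lambda)$ is the solution with
\begin{equation}\label{eq:jost}
\phi_+=e^{i\lambda x}(1+o(1)),\qquad \partial_x\phi_+=i\lambda e^{i\lambda x}(1+o(1)),\qquad r\to\infty,
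\end{equation}
in closed subsectors of $-\pi<\arg(\lambda r)<2\pi$. It is holomorphic for $\lambda$ on the logarithmic plane, where $-\lambda$ will mean $e^{i\pi}\lambda$. Put
\[
[\psi_1,\psi_2]:=\psi_1\partial_x\psi_2-\psi_2\partial_x\psi_1,\qquad W(\lambda):=[\phi_-(\lambda),\phi_+(\lambda)].
\]

For $\Lambda=0$, $\QNM_\ell$ is the set of zeros of $W$ in $-\pi/2<\arg\lambda<3\pi/2$. For $\Lambda>0$, it is the set of zeros of the entire function
\[
W(\lambda)\,\Gamma(1-i\lambda/\kappa_-)^{-1}\,\Gamma(1-i\lambda/\kappa_+)^{-1}.
\]
Multiplicity is the order of the zero. Up to a sign the resolvent kernel is $\phi_-(x)\phi_+(x')/W$ for $x<x'$. Its poles are therefore the elements of $\QNM_\ell$, with the same orders, except that for $\Lambda>0$ the order may drop at the points
\begin{equation}\label{eq:skip}
-ij\kappa_\pm,\qquad j=1,2,\dots.
\end{equation}
Such cancellations do occur for de Sitter space \cite{HX1}.

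The operator $-\partial_x^2+V_\ell$ is non-negative, because $V_\ell\ge r^{-1}\partial_x^2r$. Together with reality of $V_\ell$ and constancy of Wronskians this gives the familiar facts
\begin{equation}\label{eq:Wfacts}
W(\lambda)\ne0\ \ (\Im\lambda>0),\qquad W(-\bar\lambda)=\overline{W(\lambda)},\qquad |W(\lambda)|\ge2\lambda\ \ (\lambda>0).
\end{equation}

\subsection{Monodromy}
Define
\begin{equation}\label{eq:defD}
\DD(\lambda):=(e^{2\pi\lambda/\kappa_-}-1)(1-e^{-2\pi\lambda/\kappa_+})\frac{W(\lambda)W(-\lambda)}{4\lambda^2},
\end{equation}
omitting the second factor if $\Lambda=0$. By \eqref{eq:Wfacts}, the QNM in $\Im\lambda<0$ (for $\Lambda=0$, in the open fourth quadrant) are exactly the zeros of $\DD$ there, with multiplicities.

Let $M_\pm$ denote the continuation of solutions on $(u_+,u_-)$ counterclockwise around $u_\pm$. For $\Lambda>0$ let $M$ be the monodromy along a simple counterclockwise loop enclosing $[u_+,u_-]$ and not $u_0$. It has determinant $1$.

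\begin{lemm}\label{l:mono}
We have
\begin{align}
\DD(\lambda)&=e^{2\pi\lambda/\kappa_-}-e^{\pi\lambda/\kappa_-}\frac{[\phi_+(-\lambda),M_-\phi_+(\lambda)]}{2i\lambda},&&\Lambda=0,\label{eq:D0}\\
\DD(\lambda)&=e^{2\pi\lambda/\kappa_-}+e^{-2\pi\lambda/\kappa_+}-e^{-\pi\lambda/\kappa_0}\tr M,&&\Lambda>0.\label{eq:D1}
\end{align}
Thus $\DD$ is holomorphic in $|\arg\lambda|<\pi$ if $\Lambda=0$. If $\Lambda>0$, then $\Delta:=e^{\pi\lambda/\kappa_0}\DD$ is entire and $\Delta(-\bar\lambda)=\overline{\Delta(\lambda)}$.
\end{lemm}

\begin{proof}
It is enough to take $\lambda>0$. With $\tau_\pm=e^{\pi\lambda/\kappa_\pm}$, the solutions $\phi_\pm(\lambda)$ and $\phi_\pm(-\lambda)$ are eigenvectors of $M_\pm$ with eigenvalues $\tau_\pm$ and $\tau_\pm^{-1}$. Also
\[
[\phi_-(\lambda),\phi_-(-\lambda)]=[\phi_+(-\lambda),\phi_+(\lambda)]=2i\lambda .
\]
Hence $\phi_+(\lambda)-(2i\lambda)^{-1}W(\lambda)\phi_-(-\lambda)$ is a multiple of $\phi_-(\lambda)$. The first diagonal entry of $M_-$ in the basis $\phi_+(\lambda),\phi_+(-\lambda)$ is therefore
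\[
M_{11}=\frac{[\phi_+(-\lambda),M_-\phi_+(\lambda)]}{2i\lambda}=\tau_--(\tau_--\tau_-^{-1})\frac{W(\lambda)W(-\lambda)}{4\lambda^2}.
\]
This is \eqref{eq:D0}. For $\Lambda>0$,
\[
\tr M=\tr M_+M_-=\tau_+M_{11}+\tau_+^{-1}(\tau_-+\tau_-^{-1}-M_{11}),
\]
and multiplication by $\tau_-/\tau_+=e^{-\pi\lambda/\kappa_0}$ gives \eqref{eq:D1}. By \eqref{eq:defD}, $\Delta$ is even and real on the real axis.
\end{proof}

The following rough bound disposes of the low angular momenta.

\begin{lemm}\label{l:rough}
For all $\ell$ and $R\ge2$, $|\QNM_\ell\cap\{1\le|\lambda|\le R\}|\le C(R+L^2\log R)$.
\end{lemm}

\begin{proof}
By \eqref{eq:Wfacts}, $|\DD(\lambda)|\ge c$ for $\lambda\ge1$. If $\Lambda>0$, Gronwall's inequality on a fixed loop gives $|\DD|\le e^{C(|\lambda|+L)}$, and Jensen's formula concludes the proof.

Let $\Lambda=0$ and $|\lambda|\ge\frac14$, with $\arg\lambda$ in a bounded interval. On the ray $\arg(\lambda r)=\pi/2$, $|r|\ge10m$, the function $\Im(\lambda x)$ increases, and $\tilde\phi=e^{-i\lambda x}\phi_+$ solves
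\[
\tilde\phi(x)=1+\int_x^\infty\frac{e^{2i\lambda(x'-x)}-1}{2i\lambda}V_\ell(x')\tilde\phi(x')\,dx'.
\]
So $\tilde\phi$ and $\partial_x\tilde\phi$ are bounded by $e^{CL^2}$ on the ray. Gronwall's inequality on paths of bounded length and \eqref{eq:D0} now give $|\DD|\le e^{C(|\lambda|+L^2)}$ for $|\arg\lambda|\le3\pi/4$. For $s\ge1$ map $\{s/4<|\lambda|<4s,\ |\arg\lambda|<3\pi/4\}$ conformally to the unit disc, sending $s$ to $0$. Jensen's formula shows that $\DD$ has at most $C(s+L^2)$ zeros with $s\le|\lambda|\le2s$, $|\arg\lambda|\le\pi/2$. It remains to sum over dyadic $s$.
\end{proof}

\section{Complex actions}\label{s:act}

\subsection{Periods on a hyperbola}
The function $F$ is holomorphic off $[1,\infty)$, and
\[
F(z)=\frac1{2\pi}\int_0^1t^{-1/6}(1-t)^{-5/6}(1-zt)^{-1/6}\,dt .
\]
Consequently $F'>0$ on $(-\infty,1)$, and
\begin{equation}\label{eq:F}
|\arg F(z)|\le\pi/6,\qquad \Re F(z)\ge c\br{z}^{-1/6},\qquad \Im z\cdot\Im F(z)\ge0 .
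\end{equation}
We need three more classical facts \cite[15.4.21, 15.2.3, 15.8.2]{DLMF}. The singularity of $F$ at $1$ is logarithmic. For $z>1$,
\begin{equation}\label{eq:jump}
\Im F(z+i0)=\tfrac12F(1-z).
\end{equation}
For large $|z|$, $F(z)=(-z)^{-1/6}f_1(1/z)+(-z)^{-5/6}f_2(1/z)$, with $f_j$ holomorphic near $0$.

For $\Re\omega>0$ put
\[
T(\omega):=2\pi F\big(27m^2(\omega_0^2-\omega^2)\big),\qquad J(\omega):=\int_1^\infty T(t\omega)\frac{dt}{t^2}.
\]
The function $J$ extends continuously to $\Re\omega\ge0$, with the exception of $\omega=0$ when $\Lambda=0$. For large $|\omega|$ it is a convergent power series in $\omega^{-1/3}$ without constant term. By \eqref{eq:F},
\begin{equation}\label{eq:J}
|\arg J(\omega)|\le\pi/6,\qquad \Re J(\omega)\ge c\br{\omega}^{-1/3}.
\end{equation}

For $u=u_1+iu_2$ we have $\Im P=2u_2(u_1-3mu_1^2+mu_2^2)$. So $P$ is real exactly on the real axis and on the hyperbola $u_2^2=3u_1^2-u_1/m$. Let $\gamma$ be its left branch, oriented downwards, and $\gamma'$ its right branch. They pass through $0$ and $u_c$ respectively, and their tangents make angles less than $\pi/6$ with the vertical. Since $P$ has no other critical points,
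\begin{equation}\label{eq:hyp}
P\le0\ \text{ on }\gamma,\qquad P\ge P(u_c)\ \text{ on }\gamma' .
\end{equation}
Let $\Omega_1$ be the part of the upper half-plane between $\gamma$ and $\gamma'$, and $\Omega_2$ the part of the lower half-plane to the left of $\gamma$. In both of them $\Im P>0$.

\begin{lemm}\label{l:J}
For $\Re\omega>0$, with the principal square root,
\begin{equation}\label{eq:Jint}
J(\omega)=i\int_\gamma\frac{du}{\omega+\sqrt{\omega^2-p}},\qquad\quad S(\omega)=\frac{\omega}{\kappa_-}-\frac{J(\omega)}{2\pi}.
\end{equation}
\end{lemm}

\begin{proof}
We first show that $T(\omega)=i\int_\gamma(\omega^2-p)^{-1/2}du$. Both sides are holomorphic in $\Re\omega>0$, so we may assume that $E:=\omega_0^2-\omega^2$ is small. With $z=u-u_c$ we have $\omega^2-p=z^2(1+2mz)-E$, and for $E=0$ the square root is $-z(1+2mz)^{1/2}$. Deform $\gamma$ to a small circle around $u_c$ and expand in $E$. The integral becomes
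\[
2\pi\sum_{k\ge0}\frac{(\frac12)_k}{k!}E^k\operatorname*{Res}_{z=0}\frac{(1+2mz)^{-k-1/2}}{z^{2k+1}}
=2\pi\sum_{k\ge0}\frac{(\frac12)_{3k}(4m^2E)^k}{k!\,(2k)!}=2\pi F(27m^2E).
\]
The first formula in \eqref{eq:Jint} follows for $\omega>0$, and hence in general, from
\[
\int_1^\infty(t^2\omega^2-p)^{-1/2}t^{-2}dt=\big(\omega+\sqrt{\omega^2-p}\big)^{-1}.
\]

Next, $(J/\omega)'=-T/\omega^2=-2\pi(S/\omega)'$, so $2\pi S+J=\omega J(\omega_0)/\omega_0$. At $\omega=\omega_0$ the integrand in \eqref{eq:Jint} equals $(\omega_0-\sqrt{\omega_0^2-p})/p$ and is meromorphic to the right of $\gamma$. The root takes the value $\omega_0$ at $u_+$ and $-\omega_0$ at $u_-$. The only pole is thus $u_-$, with residue $-\omega_0/\kappa_-$, and $J(\omega_0)=2\pi\omega_0/\kappa_-$.
\end{proof}

\subsection{The curve $G$}
By \eqref{eq:J} and \eqref{eq:Jint} we can fix $\delta_1>0$ so that
\begin{equation}\label{eq:Sneg}
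\Re S(\omega)\le-c\br{\omega}^{-1/3}\quad\text{if}\quad 0\le\Re\omega\le2\delta_1\br{\omega}^{-1/3}.
\end{equation}
Put $\Sigma:=\{\omega:\Re\omega\ge\delta_1\br{\omega}^{-1/3}\}$.

\begin{lemm}\label{l:G}
For each $y\in\mathbb R$ the equation $S(\omega)=-iy$ has a unique solution $G(y)$ in $\Re\omega>0$. The function $G$ is real analytic, $G(-y)=\overline{G(y)}$, and
\begin{equation}\label{eq:bilip}
|S(\omega)+iy|\asymp|\omega-G(y)|,\qquad \omega\in\Sigma,\ y\in\mathbb R .
\end{equation}
For $y\ge0$, $-\Im G(y)\asymp y$ and $(\arg G)'<0$. For large $y$, $G(y)/y$ is a convergent power series in $y^{-1/3}$ with constant term $-i\kappa_-$.
\end{lemm}

\begin{proof}
The solutions are the fixed points of $\omega\mapsto\kappa_-(J(\omega)/2\pi-iy)$. By \eqref{eq:J} this is a holomorphic self-map of the right half-plane which is not onto. The Schwarz--Pick lemma shows that it has at most one fixed point, and that its derivative there has modulus less than $1$. In particular $S'\ne0$ at a solution, so the set of $y$ for which a solution exists is open. It contains $0$, as $S(\omega_0)=0$. It is closed, because for bounded $y$ the solutions are bounded and, by \eqref{eq:Sneg}, stay in $\Sigma$. This gives existence, uniqueness, analyticity and symmetry. The expansion at infinity follows by inverting $S(\omega)=\kappa_-^{-1}\omega(1+\OO(\omega^{-4/3}))$ in the variable $\omega^{-1/3}$.

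The quotient
\[
\frac{S(\omega)+iy}{\omega-G(y)}=\frac1{\kappa_-}-\frac{J(\omega)-J(G(y))}{2\pi(\omega-G(y))}
\]
is continuous and non-zero on $\Sigma\times\mathbb R$. It tends to $1/\kappa_-$ at infinity, since $J$ is bounded on $\Sigma$ and $J'(\omega)\to0$ as $|\omega|\to\infty$, $\Re\omega>0$. This proves \eqref{eq:bilip}. Taking $\omega=G(-y)$ there gives $|\Im G(y)|\asymp|y|$.

Finally, $\omega S'=S+T/2\pi$ shows that
\begin{equation}\label{eq:ode}
\frac{G'}{G}=\frac{1}{y+iF\big(27m^2(\omega_0^2-G^2)\big)},\qquad G(0)=\omega_0 .
\end{equation}
Since $\Re F>0$, the right side has negative imaginary part. Hence $(\arg G)'<0$ and $\Im G(y)<0$ for $y>0$.
\end{proof}

\subsection{The imaginary axis}
Let $\Lambda>0$, and put
\[
Z(\omega):=\pi\omega/\kappa_0+J(\omega),\qquad \rho(s):=F\big(27m^2(\sigma_0^2-s^2)\big).
\]

\begin{lemm}\label{l:B}
We have $\Im Z(-i\sigma)=0$ for $0\le\sigma\le\sigma_0$, and $\Im Z(-i\sigma)=-\pi B(\sigma)$ for $\sigma\ge\sigma_0$. Moreover,
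\begin{equation}\label{eq:ImB}
\Im B(\sigma)\ge\Im\sigma/\kappa_0\quad\text{for}\quad\Re\sigma>0,\ \Im\sigma\ge0 .
\end{equation}
On $[\sigma_0,\infty)$, $B'\asymp1$ and $B''<0$, and $B''$ is bounded in $\Re\sigma\ge\sigma_0$. The inverse $H$ of $B|_{[\sigma_0,\infty)}$ is real analytic, and for large $y$, $H(y)/y$ is a convergent power series in $y^{-1/3}$ with constant term $\kappa_0$.
\end{lemm}

\begin{proof}
By \eqref{eq:kappa}, $\int_\gamma du/p=\pi i/\kappa_0$. So \eqref{eq:Jint} gives $Z(\omega)=-i\int_\gamma\sqrt{\omega^2-p}\,du/p$. This is real for $-\sigma_0^2<\omega^2\le0$, by the symmetry of $\gamma$. On the other hand, \eqref{eq:jump} and $27m^2(\omega_0^2+\sigma_0^2)=1$ give
\[
\Im J(-i\sigma)=\pi\sigma\int_{\max(\sigma,\sigma_0)}^\infty\rho(s)\frac{ds}{s^2}.
\]
Comparing the two for $\sigma<\sigma_0$, we find $\int_{\sigma_0}^\infty\rho(s)s^{-2}ds=1/\kappa_0$. The formula for $\Im Z$ follows, and so does
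\[
B(\sigma)=\frac{\sigma}{\kappa_0}-\int_1^\infty\rho(t\sigma)\frac{dt}{t^2}.
\]
This identity gives the expansions at infinity. It also gives \eqref{eq:ImB}, since $\Im\rho\le0$ in the first quadrant. The remaining claims follow from $B'=(B+\rho)/\sigma$ and $B''=\rho'/\sigma$.
\end{proof}

\section{WKB approximation along global paths}\label{s:wkb}

Let $\lambda=L\omega$, where $\omega$ is in the closed fourth quadrant $\mathcal Q$. We write
\[
\sigma:=i\omega,\qquad w:=\sigma^2-\sigma_0^2,\qquad Q:=P+w=p-\omega^2,
\]
so that $\Im w\ge0$ and \eqref{eq:RW} reads $\partial_x^2\psi=(L^2Q+pU)\psi$. We assume that $w\ne0$ and put
\[
\eta:=L^{-1}\big(\br{\omega}^{1/3}+\Lambda|w|^{-1}\big).
\]
This section proves the following formula.

\begin{prop}\label{p:main}
There exists $\eta_1>0$ such that for $\omega\in\mathcal Q$ with $\eta\le\eta_1$,
\begin{equation}\label{eq:main}
e^{-LJ(\omega)}\DD(L\omega)=1+e^{2\pi LS(\omega)}+\chi\,e^{2\pi iLB(\sigma)}+\OO(\eta).
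\end{equation}
Here $\chi=1$ if $\Lambda>0$ and $\Re w>0$. Otherwise that term is absent, and we write $\chi=0$.
\end{prop}

\subsection{Progressive paths}
Let $\mathcal C$ be a piecewise smooth path in the $u$-plane on which $upQ\ne0$, and choose $Q^{1/4}$ continuously along it. Put $d\xi=Q^{1/2}dx$ and $\xi(\mathcal C)=\int_{\mathcal C}d\xi$. As in \cite[Chapter 6]{Ol}, $\mathcal C$ is {\em progressive} if $\Re d\xi\ge0$ on it. We call it {\em admissible} if in addition, with constants independent of $\omega$,
\begin{itemize}
\item[(a)] $|Q|\ge c(|w|+|u|^2+|u|^3)$ and $|u|\le C\br{w}^{1/3}$ on $\mathcal C$;
\item[(b)] the part of $\mathcal C$ in $\{|u|\le s\}$ has length at most $Cs$, for every $s>0$;
\item[(c)] if $\Lambda>0$, then $|u|\ge c\min(1,|w|^{1/2})$ on $\mathcal C$.
\end{itemize}
To a solution $\psi$ we associate $v=Q^{1/4}\psi$ and $v_\pm=\frac12(v\pm L^{-1}\partial_\xi v)$. For two solutions,
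\begin{equation}\label{eq:wr}
[\psi,\tilde\psi]=2L(v_-\tilde v_+-v_+\tilde v_-).
\end{equation}

\begin{lemm}\label{l:LG}
If $\mathcal C$ is admissible and $\eta\le1$, the matrix which takes $(v_+,v_-)$ at the beginning of $\mathcal C$ to $(v_+,v_-)$ at its end is
\[
e^{L\xi(\mathcal C)}\big(\diag(1,e^{-2L\xi(\mathcal C)})+\OO(\eta)\big).
\]
\end{lemm}

\begin{proof}
The Liouville transformation gives $\partial_\xi^2v=(L^2+q)v$, with $q\,d\xi=\Theta\,du$ and
\begin{align*}
\Theta&=Q^{-1/4}\big(p\,(Q^{-1/4})'\big)'-UQ^{-1/2}\\
&=Q^{-1/2}\Big(-\frac{P'^2+pP''}{4Q}+\frac{5pP'^2}{16Q^2}-U\Big).
\end{align*}
Hence $dv_\pm=\pm Lv_\pm\,d\xi\pm(2L)^{-1}(v_++v_-)\Theta\,du$. Once $e^{L\xi}$ is factored out, the propagator for $\Theta=0$ has norm at most $1$ along a progressive path. By Duhamel's formula and Gronwall's inequality it suffices to show that $\int_{\mathcal C}|\Theta||du|\le CL\eta$.

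For $|u|\ge1$ we have $|\Theta|\le C|u|^{-1/2}$, which contributes $\OO(\br{w}^{1/6})=\OO(\br{\omega}^{1/3})$. For $|u|\le1$ and $\Lambda>0$ we have $|\Theta|\le C|u|^{-3}$, which by (c) contributes $\OO(1+|w|^{-1})$. For $|u|\le1$ and $\Lambda=0$, use $p=P$, $P'^2=4P+\OO(u^3)$ and $P/Q=1-w/Q$:
\[
Q^{1/2}\Theta=-\frac32\frac PQ+\frac54\frac{P^2}{Q^2}+\frac14+\OO(u)=\OO(|w/Q|+|u|).
\]
Thus $|\Theta|\le C|w|(|w|+|u|^2)^{-3/2}+C$, which contributes $\OO(1)$.
\end{proof}

Our paths will be modified in two ways.

\smallskip\noindent{\em Turns near $u=\infty$.} Let $\varrho=C_0\br{w}^{1/3}$, with $C_0$ large. For $|u|\ge\varrho$ and $|\arg u|\le\pi$ put $\zeta=i(2/m)^{1/2}u^{-1/2}$. Then $d\xi=\pm(1+\OO(C_0^{-1}))d\zeta$, and $\Re\zeta$ has the sign of $\arg u$. Take two points on $|u|=\varrho$ whose arguments $(\theta_1,\theta_2)$ are close to one of the pairs
\begin{equation}\label{eq:turns}
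(-\tfrac{2\pi}3,\tfrac{2\pi}3),\qquad(-\pi,\tfrac\pi2),\qquad(\pi,-\tfrac\pi3).
\end{equation}
The {\em turn} from the first to the second is the straight segment joining them in the $\zeta$-plane. On it $|u|\asymp\varrho$, and it makes the angle $|\theta_1+\theta_2|/4\le\pi/4$ with the horizontal. If a progressive path runs outwards in the direction $\theta_1$, then $|\Re\zeta|$ decreases along it, and the turn continues to move $\Re\zeta$ in the same direction. So the path stays progressive along the turn. A turn crosses the real axis to the right of $u_-$, and changes $\arg Q$ by $3(\theta_2-\theta_1)+\OO(C_0^{-1})$.

\smallskip\noindent{\em Detours at $u=0$, for $\Lambda>0$.} Suppose that a fixed smooth curve through $0$ satisfies $|\arg d\xi|\le5\pi/12$. Displace it, in the direction of its normal at $0$, by $\epsilon(d-|u|)_+$, where $d=\epsilon\min(1,|w|^{1/2})$. On the displaced part, $Q/w$ and $p/p(0)$ are $1+\OO(\epsilon^2)$, and the direction changes by $\OO(\epsilon)$. For a small fixed $\epsilon$ the new path is progressive and satisfies (c). The side of the detour is immaterial, as the monodromy at $0$ is trivial.

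\subsection{The case $\Re w\le0$}
On $\gamma$ choose $Q^{1/2}=i\sqrt{\omega^2-p}$. By \eqref{eq:hyp}, $\omega^2-p=-w-P$ has non-negative real part and $|Q|^2\ge|w|^2+|P|^2$. Furthermore,
\[
d\xi=\sqrt{\omega^2-p}\;\frac{i\,du}{|p|},\qquad\text{so that}\qquad|\arg d\xi|\le\frac\pi4+\frac\pi6 .
\]
Close up $\gamma\cap\{|u|\le\varrho\}$ by the first turn in \eqref{eq:turns}, and add a detour if $\Lambda>0$. We obtain an admissible counterclockwise loop $\mathcal C$, along which $\arg Q$ increases by $4\pi$. So $Q^{1/2}$ returns to its initial value and $Q^{1/4}$ changes sign. When $\Lambda=0$, we regard $\mathcal C$ as an open path which starts and ends at $u=0$.

The form $(Q^{1/2}-\sigma)dx=-du/(Q^{1/2}+\sigma)$ is $\OO(|u|^{-3/2})du$ at infinity. Pushing the turn to infinity and using \eqref{eq:Jint}, we obtain
\begin{equation}\label{eq:period}
\int_{\mathcal C}(Q^{1/2}-\sigma)\,dx=J(\omega).
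\end{equation}
For $\Re\omega=0$ this holds by continuity.

If $\Lambda>0$, then $\int_{\mathcal C}\sigma\,dx=\pi\omega/\kappa_0$, so $\xi(\mathcal C)=Z$. By \eqref{eq:J}, $L\Re Z\ge L\Re J\ge c/\eta$. Lemma \ref{l:LG}, with the sign change of $Q^{1/4}$, gives
\begin{equation}\label{eq:trI}
\tr M=-e^{LZ}(1+\OO(\eta)).
\end{equation}

\subsection{The case $\Re w>0$}
Now $0\le\arg w<\pi/2$. We use the principal branch of $Q^{1/2}$ on the following three curves.

The curve $\alpha_0$ is the real half-line from $u_0$ to $-\infty$. On it $dx>0$ and $P\ge0$.

The curve $\alpha_2$, needed only for $\Lambda>0$, comes from infinity along the lower half of $\gamma'$ to $u_c$, and then follows the real axis to $u_+$. On it $-\pi/2\le\arg dx\le0$ and $P>0$.

The curve $\alpha_1$ is a trajectory of $du/dx=-p(u)$ with $x$ real and increasing. Near $u=\infty$, $x=x(\infty)-(4mu^2)^{-1}(1+\OO(1/u))$. So one such trajectory leaves $\infty$ in the direction $\arg u=\pi/2$, inside $\Omega_1$, and we take this one. By \eqref{eq:hyp}, the field $-p$ is horizontal on $\gamma$ and $\gamma'$ and points into $\Omega_1$. The real axis is invariant, so $\alpha_1$ stays in $\Omega_1$. There $\Im u$ is strictly decreasing. The limit set of $\alpha_1$ is therefore a compact invariant subset of $[0,u_c]$, which means that $\alpha_1$ ends at $u_+$. At that end $\arg P\to0$. For $\Lambda>0$ this is because $P(u_+)>0$. For $\Lambda=0$ it is because $\Re x\to+\infty$ with $\Im x$ fixed, which forces $\arg r\to0$. At the other end $\arg P\to\pi/2$. Consequently $0<\arg P\le\pi-c$ on $\alpha_1$.

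On $\alpha_0$ and $\alpha_2$ we have $0\le\arg Q^{1/2}\le\pi/4$, and on $\alpha_1$ we have $0\le\arg Q^{1/2}\le\pi/2$. So all three curves are progressive. They satisfy (b), and also the lower bound in (a), since $|P|\asymp|u|^2+|u|^3$ on them and the angle between $P$ and $w$ is at most $\pi-c$.

Let $\beta_1$ consist of $\alpha_0$, the second turn in \eqref{eq:turns}, and $\alpha_1$. Let $\beta_2$ consist of $\alpha_0$, the third turn, and $\alpha_2$. (The curves $\alpha_j$ are cut at $|u|=\varrho$.) After the turn, $\arg Q$ differs from its principal value by $4\pi$ on $\beta_1$ and by $-4\pi$ on $\beta_2$. Thus $Q^{1/2}$ is again principal, both paths are progressive, and $Q^{1/4}$ has changed sign.

Suppose that $\Im w>0$. On the closures of $\Omega_1$ and $\Omega_2$ we then have $\Im Q>0$ and $Q^{1/2}=i\sqrt{\omega^2-p}$, and the form $du/(Q^{1/2}+\sigma)$ is holomorphic. Let $\mathcal C$ be $\beta_1$ followed by the real segment from $u_+$ to $u_0$; for $\Lambda=0$ it is just $\beta_1$. Deforming $\mathcal C$ to $\gamma$ across $\Omega_1$ and $\Omega_2$ shows that \eqref{eq:period} holds for this $\mathcal C$ too. By continuity it also holds for $w>0$.

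Now let $\Lambda>0$. We move the endpoints off the poles. Here $|\sigma|\ge\sigma_0$ and $|\arg\sigma|\le\pi/4$, and $Q^{1/2}=\sigma(1+\OO(|p|))$ near $u_0$ and $u_+$. So in small fixed discs around these points every path with $|\arg dx|\le\pi/8$ is progressive. In such a disc $x$ is a logarithmic coordinate, with $\Re x\to-\infty$ at $u_0$ and $\Re x\to+\infty$ at $u_+$. Using long straight segments in $x$, we can therefore fix $a\in(u_0,0)$ and $b\in(0,u_+)$ and make both $\beta_j$ into admissible paths from $a$ to $b$. We let $\beta_1$ leave $a$ through the lower half-plane and reach $b$ through the upper one, and we let $\beta_2$ do the opposite. Let $\beta_0$ be the segment from $a$ to $b$, with a detour at $0$. It is admissible too, since $dx>0$ and $P\ge0$ on $[a,b]$.

Going along $\beta_1$ and back along $\beta_0$ gives a counterclockwise loop around $[u_+,u_-]$, and $\beta_2$ gives the inverse loop. The transfer matrices $\mathsf T_j$ of \eqref{eq:RW} along $\beta_j$ thus satisfy $\mathsf T_1=\mathsf T_0M$ and $\mathsf T_2=\mathsf T_0M^{-1}$. Since $\det M=1$,
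\[
(\tr M)\,\mathsf T_0=\mathsf T_1+\mathsf T_2 .
\]
Express this in the variables $v_\pm$, with the principal $Q^{1/4}$ at $a$ and $b$, and take the first diagonal entry. Lemma \ref{l:LG} gives
\[
\tr M=-e^{LZ_1}(1+\OO(\eta))-e^{LZ_2}(1+\OO(\eta)),\qquad Z_j:=\xi(\beta_j)-\xi(\beta_0).
\]
As before, \eqref{eq:period} shows that $Z_1=Z$. For $w>0$, the path $\beta_2$ can be deformed to the mirror image of $\beta_1$ without crossing zeros of $Q$, because the non-real zeros lie on $\gamma$. So in that case $Z_2=\overline{Z_1}$, and $Z_2-Z_1=2\pi iB(\sigma)$ by Lemma \ref{l:B}. Locally in $\omega$ the $Z_j$ are integrals over fixed paths, and hence they are holomorphic near each $\omega$ under consideration. The identity therefore holds for all of these $\omega$. By \eqref{eq:ImB}, $|e^{2\pi iLB}|\le1$, and so
\begin{equation}\label{eq:trII}
\tr M=-e^{LZ}\big(1+e^{2\pi iLB(\sigma)}+\OO(\eta)\big).
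\end{equation}

\subsection{Proof of Proposition \ref{p:main}}
By \eqref{eq:Jint}, $e^{-LJ}e^{2\pi\lambda/\kappa_-}=e^{2\pi LS}$. For $\Lambda>0$ it remains to insert \eqref{eq:trI} or \eqref{eq:trII} in \eqref{eq:D1}, noting that
\[
|e^{-LJ}e^{-2\pi\lambda/\kappa_+}|\le e^{-c/\eta}.
\]

Let $\Lambda=0$. In both cases we have found an admissible path $\mathcal C$ from $0$ to $0$ which satisfies \eqref{eq:period}. It leaves through the closed lower half-plane, crosses $(u_-,\infty)$, and returns through the upper half-plane. So it continues $\phi_+(\lambda)$ to $M_-\phi_+(\lambda)$. At both ends $Q^{1/2}\to\sigma$, where $L\sigma=i\lambda$. The limiting values of $\arg r$ at the beginning and at the end are $(\pi/2,-\pi/2)$ if $\Re w\le0$, and $(\pi,0)$ if $\Re w>0$. Hence \eqref{eq:jost} applies to $\phi_+(\lambda)$ at the beginning and to $\phi_+(-\lambda)$ at the end.

Cut $\mathcal C$ at points $u'$ and $u''$ which tend to its beginning and end. Let $x'$ and $x''$ be the values of $x$ there, obtained by continuation from $(0,u_-)$ into the lower and the upper half-plane. Then
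\begin{align*}
(v_+,v_-)&=Q^{1/4}(u')\,e^{i\lambda x'}\big((1,0)+o(1)\big)&&\text{for $\phi_+(\lambda)$ at $u'$},\\
(v_+,v_-)&=Q^{1/4}(u'')\,e^{-i\lambda x''}\big((0,1)+o(1)\big)&&\text{for $\phi_+(-\lambda)$ at $u''$}.
\end{align*}
Also $Q^{1/4}(u')Q^{1/4}(u'')\to-\sigma$, and the integral of $dx$ over the cut path is $x''-x'+i\pi/\kappa_-$. Lemma \ref{l:LG}, \eqref{eq:wr} and \eqref{eq:period} give, in the limit,
\[
\frac{[\phi_+(-\lambda),M_-\phi_+(\lambda)]}{2i\lambda}=-e^{LJ-\pi\lambda/\kappa_-}(1+\OO(\eta)).
\]
Together with \eqref{eq:D0}, this is \eqref{eq:main}. \qed

\section{Location of the modes}\label{s:zeros}

We now prove Theorem \ref{t:2}. We take $L$ large and $|\omega|\le\varepsilon_1L^3$ with $\varepsilon_1$ small, so that $\eta_0:=L^{-1}\br{\omega}^{1/3}$ is as small as needed. The theorem will hold with $\varepsilon\ll\varepsilon_1$. Let $\widetilde\DD(\omega)$ be the left side of \eqref{eq:main}. By \eqref{eq:Wfacts} it suffices to find the QNM in $L\mathcal Q$.

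\subsection{Modes in $\Sigma$}
On $\Sigma\cap\mathcal Q$ we have $\eta\le C\eta_0$. Since $\Im\sigma=\Re\omega$, \eqref{eq:ImB} gives $\chi|e^{2\pi iLB}|\le e^{-c/\eta_0}$ there. So
\begin{equation}\label{eq:inS}
\widetilde\DD=1+e^{2\pi LS}+\OO(\eta_0).
\end{equation}
At a zero, $|LS(\omega)+i\nu|\le C\eta_0$ for some $\nu\in\mathbb Z+\frac12$. By \eqref{eq:bilip}, $|\omega-G(\nu/L)|\le C\eta_0/L$. As $\Im G(y)\asymp-y$ and $\Im\omega\le0$, we must have $\nu>0$.

Conversely, let $\nu\in\mathbb N+\frac12$. Consider the disc with centre $G(\nu/L)$ and radius $C_1\eta_0/L$, where $C_1$ is large and $\eta_0$ is evaluated at the centre. By \eqref{eq:Sneg} and Lemma \ref{l:G}, these discs are disjoint and lie in $\Sigma\cap\mathcal Q$, provided that $\eta_0$ is small in terms of $C_1$. By \eqref{eq:bilip}, $1+e^{2\pi LS}$ has exactly one zero in each disc, and its modulus on the boundary is at least $cC_1\eta_0$. By Rouch\'e's theorem $\widetilde\DD$ has exactly one zero in the disc. This gives the simple modes $\lambda_{\ell,n}$ and the estimate \eqref{eq:lam}.

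\subsection{Modes near the imaginary axis}
In the closure of $\mathcal Q\setminus\Sigma$, \eqref{eq:Sneg} shows that
\begin{equation}\label{eq:outS}
\widetilde\DD=1+\chi\,e^{2\pi iLB(\sigma)}+\OO(\eta),\qquad\text{if }\eta\le\eta_1 .
\end{equation}
For $\Lambda=0$ we have $\chi=0$ and $\eta=\eta_0$. There are then no zeros, and the proof is complete.

Let $\Lambda>0$, and fix a large integer $n_0$. For $n\ge n_0$ we count the zeros of $\Delta(L\omega)=e^{LZ}\widetilde\DD$ in
\[
\mathcal R_n:=\{\omega:\ |\Re\omega|<\delta_1\br{\omega}^{-1/3},\ -H(n/L)<\Im\omega<0\}.
\]
On the right half of $\partial\mathcal R_n$ we have $|w|\ge cn_0/L$, so $\eta\le C(\eta_0+1/n_0)$ is small. We claim that $\Re\widetilde\DD>0$ there. On the top side $\chi=0$. On the right side, and on the bottom side where $\Im\sigma\ge\kappa_0/L$, \eqref{eq:ImB} gives $\chi|e^{2\pi iLB}|\le e^{-2\pi}$. On the rest of the bottom side, Taylor's formula gives $L\Re B(\sigma)=n+\OO(1/L)$, so that $\Re e^{2\pi iLB}\ge0$. The claim now follows from \eqref{eq:outS}.

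Traverse this half of the boundary from $-iH(n/L)$ to $0$. By Lemma \ref{l:B}, $L\Im Z$ increases by $\pi n$. By the claim, $\arg\widetilde\DD$ changes by less than $\pi$ in modulus. Since $\Delta$ is real at both ends, $\arg\Delta$ increases by exactly $\pi n$. The left half contributes the same amount by symmetry. So $\mathcal R_n$ contains exactly $n$ zeros.

It follows that $\mathcal R_{n+1}\setminus\mathcal R_n$ contains exactly one zero, $\mu_{\ell,n}/L$. It is simple, and by symmetry it lies on the imaginary axis. At this zero $n<LB(\sigma)<n+1$, and \eqref{eq:outS} gives $LB(\sigma)=\nu+\OO(\eta)$, with $\eta\le C(\eta_0+1/\nu)$. Since $B'\asymp1$, we obtain \eqref{eq:mu} for $n\ge n_0$.

Finally, let $\omega\in\mathcal Q$ be one of the $n_0$ zeros in $\mathcal R_{n_0}$. If $|w|\le C/L$, then $\sigma=\sigma_0+\OO(1/L)$. Otherwise $\eta$ is small, and \eqref{eq:outS} forces $\chi=1$ and $|e^{2\pi iLB}|\ge\frac12$. Then $\sigma_0<\Re\sigma<H(n_0/L)$ and $\Im\sigma\le C/L$, so again $\sigma=\sigma_0+\OO(1/L)$. Labelling these zeros in any order gives \eqref{eq:mu} for $n<n_0$. \qed

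\section{Counting}\label{s:count}

We prove Theorem \ref{t:1}. For a positive function $g$ on $[0,\infty)$ put
\[
N^g(R):=\sum_{L,\nu\in\mathbb N+\frac12,\ Lg(\nu/L)\le R}2L .
\]
Let $N^0:=2N^{|G|}+N^H$, where the last term is omitted if $\Lambda=0$. Both $|G|$ and $H$ satisfy the hypotheses of Lemma \ref{l:lat} in the appendix. Indeed, the expansions at infinity are given by Lemmas \ref{l:G} and \ref{l:B}. Neither function is affine, since $|G|$ is even and unbounded, and $B''<0$. Integrating by parts,
\[
\frac23\int_0^\infty\frac{dy}{H(y)^3}=2\int_{\sigma_0}^\infty\frac{B(\sigma)}{\sigma^4}\,d\sigma=\int_{\sigma_0}^\infty\frac{\rho(s)}{s^4}\,ds .
\]
Hence, for some $\delta>0$,
\begin{equation}\label{eq:N0}
N^0(R)=c(m,\Lambda)R^3+\OO(R^{2-\delta}).
\end{equation}

We now compare $N$ with $N^0$. The terms with $L\le R^{1/3}$ contribute $\OO(R^{5/3})$ to both; for $N$ this is Lemma \ref{l:rough}. If $L>R^{1/3}$ and $R$ is large, then Theorem \ref{t:2} lists all the modes with $|\lambda|\le R$. They have $|\lambda|\asymp L+\nu$, so only the pairs with $L+\nu\le CR$ matter. For these the error in \eqref{eq:lam} is $\OO(R^{-1/9})$, and so is the error in \eqref{eq:mu} if $\nu\ge R^{1/3}$. If $\nu<R^{1/3}$, both $|\mu_{\ell,n}|$ and $LH(\nu/L)$ equal $\sigma_0L+\OO(R^{1/3})$. Such a pair can be counted differently only when $|\sigma_0L-R|\le CR^{1/3}$. There are $\OO(R^{2/3})$ of these pairs, each of weight $\OO(R)$. Altogether,
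\[
N^0(R-CR^{-1/9})-CR^{5/3}\le N(R)\le N^0(R+CR^{-1/9})+CR^{5/3}.
\]
With \eqref{eq:N0} this proves \eqref{eq:weyl}, after decreasing $\delta$.

For \eqref{eq:sector} we again discard $L\le R^{1/3}$. The modes $\mu_{\ell,n}$ have argument $-\pi/2+\OO(1/L)$, so they do not contribute. By \eqref{eq:lam} and $(\arg G)'<0$, the mode $\lambda_{\ell,n}$ is counted in $N_t(R)$ exactly when $(L,\nu)\in R\,K_t$, where
\[
K_t:=\{(s,sy):\ 0\le y\le y_t,\ 0\le s\le|G(y)|^{-1}\},
\]
apart from pairs within a bounded distance of $\partial(R\,K_t)$. The boundary of $K_t$ is rectifiable, so there are $\OO(R)$ pairs of this kind. Comparing the sum with an integral,
\[
N_t(R)=R^3\int_0^{y_t}\!\int_0^{1/|G(y)|}2s^2\,ds\,dy+\OO(R^2),
\]
which is \eqref{eq:sector}.

Finally, \eqref{eq:weyl} shows that each jump of $N$ on $[1,R]$ is $\OO(R^{2-\delta})$. The disc of radius $R$ contains $\OO(R)$ of the points \eqref{eq:skip}, so their total multiplicity is $\OO(R^{3-\delta})$. None of them lies in a sector with $t<\pi/2$. This proves the last statement of the theorem. \qed

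\appendix
\section{A weighted lattice point estimate}

Let $\vartheta(z):=\lfloor z+\frac12\rfloor-z$. We use van der Corput's estimate: if $h$ is real and $0<\tau\le|h''|\le A\tau$ on an interval $I$ of length $|I|\ge1$, then
\begin{equation}\label{eq:vdc}
\sum_{L\in I\cap(\mathbb Z+\frac12)}\vartheta(h(L))=\OO\big(A|I|\tau^{1/3}+\tau^{-1/2}\big).
\end{equation}
It follows from the second derivative test \cite[Theorem 2.2]{GK} and the Erd\H os--Tur\'an inequality.

\begin{lemm}\label{l:lat}
Let $g>0$ be real analytic on $[0,\infty)$ and not affine. Suppose that for large $y$, $g(y)/y$ is a convergent power series in $y^{-1/3}$ with positive constant term. Then for some $\delta>0$,
\[
N^g(R)=\frac23R^3\int_0^\infty\frac{dy}{g(y)^3}+\OO(R^{2-\delta}).
\]
\end{lemm}

\begin{proof}
Split $[0,\infty)$ into finitely many intervals on which $g$ is strictly monotone, and let $y_j$ be the inverse functions. Put $\varphi_j(s)=\pm s\,y_j(1/s)$, with the plus sign for increasing branches and the minus sign for decreasing ones. Each $\varphi_j$ is real analytic on a bounded open interval in $(0,\infty)$, and is not affine. At each endpoint $s_*$ it is a convergent power series in a fractional power of $|s-s_*|$. Let $X$ be the finite set of all the endpoints and all the zeros of the $\varphi_j''$. There is $k\ge1$ such that, for small $\epsilon$,
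\begin{equation}\label{eq:phi}
|\varphi_j'|+|\varphi_j''|+|\varphi_j''|^{-1}\le\epsilon^{-k}
\end{equation}
outside the $\epsilon$-neighbourhood $X_\epsilon$ of $X$.

An interval $[a,b]$ contains $b-a+\vartheta(b)+\vartheta(-a)$ points of $\mathbb Z+\frac12$, and $\vartheta(0)=0$. Apply this to the components of $\{\nu\ge0:g(\nu/L)\le R/L\}$. With sums over $j$ taken where $\varphi_j$ is defined,
\[
N^g(R)=R^2\sum_L\Phi(L/R)+\sum_j\sum_L2L\,\vartheta\big(R\varphi_j(L/R)\big)+\OO(R),
\]
where $\Phi(s):=2s^2|\{y:g(y)\le1/s\}|=2s\sum_j\varphi_j(s)$. The error accounts for the values $L/R\in X$.

The function $\Phi$ is absolutely continuous, has bounded support and vanishes at $0$. Hence
\[
\sum_L\Phi(L/R)=R\int_0^\infty\Phi(s)\,ds-\int_0^\infty\Phi'(s)\vartheta(Rs)\,ds,\qquad \int_0^\infty\Phi\,ds=\frac23\int_0^\infty g^{-3}dy .
\]
Increasing $k$ if necessary, the set $X_\epsilon$ contributes $\OO(\epsilon^{1/k})$ to the integral of $\Phi'(s)\vartheta(Rs)$. Its complement contributes $\OO(\epsilon^{-k}/R)$, by an integration by parts, as $\vartheta$ has a bounded primitive.

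In the double sum, the terms with $L/R\in X_\epsilon$ contribute $\OO(\epsilon R^2+R)$. For the others we use \eqref{eq:phi} and \eqref{eq:vdc}, with $\tau=\epsilon^k/R$ and $A=\epsilon^{-2k}$. After summation by parts they contribute $\OO(\epsilon^{-2k}R^{5/3})$. The choice $\epsilon=R^{-1/(10k)}$ completes the proof.
\end{proof}

\end{document}
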